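# Optimal Regret for Online Bin Packing with Random Arrivals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time online bin packing algorithm that packs any list arriving in random order into OPT + O(√(OPT · log(2 + min{J, OPT}))) bins in expectation, where J is the number of distinct sizes. It needs no information about the list, not even its length. For i.i.d. integer sizes with bin capacity B, this improves the regret from O(√(nB)) to O(√(n log B)). For arbitrary distributions, it improves the O(√n log^{3/4} n) bound of Rhee and Talagrand to O(√(n log n)). Both new bounds are optimal.

## 1. Introduction

Bins have capacity 1 and items have sizes in (0,1]. An online algorithm packs each item on arrival and does not know the number n of items. The *waste* of a packing is its number of bins minus the total item size. For n i.i.d. items with law F, let $EW_n^A(F)$ be the expected waste of algorithm A. Its *regret* is
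$$\mathrm{Reg}_n^A(F)=EW_n^A(F)-EW_n^{\rm OPT}(F).$$
We call F *discrete with capacity B* if all sizes are multiples of 1/B, and *perfectly packable* if $EW_n^{\rm OPT}(F)=o(n)$.

### Previous results

**Discrete distributions.** Csirik, Johnson, Kenyon, Orlin, Shor and Weber [1, Theorem 2.4] proved that the Sum-of-Squares algorithm has expected waste below $\sqrt{2nB}$ on every perfectly packable distribution. Their variant SS\* has regret $O_F(\sqrt n)$ on every discrete F, and bounded waste whenever the optimum does [1, Theorem 6.2]. Gupta and Radovanović [2] obtained regret $O(\sqrt{nB})$ for every discrete F.

**Arbitrary distributions.** The best bound I know of is $O(\sqrt n\log^{3/4}n)$, due to Rhee and Talagrand [3]. Shor proved a lower bound of $\Omega(\sqrt{n\log n})$ for the uniform distribution [4], and matched it with an algorithm tailored to that distribution [5]. Ayyadevara et al. [6] obtained ratio 1+ε for every distribution.

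**Random order.** Fischer [7] obtained ratio 1+ε in exponential time. Hebbar, Khan and Sreenivas [8] obtained ratio 3/2−ε in polynomial time. In the easier model where n is known, Liu and Li [9] obtained additive error $O(\sqrt n)$ for both i.i.d. and random-order input.

### New results

Throughout, C and c denote positive absolute constants that may change from line to line.

**Theorem 1.** There is a randomized online algorithm RB (Rank Balancing), running in expected polynomial time, with the following property. If a list L with total size S and J distinct sizes arrives in uniformly random order, then
$$\mathbb E\,\mathrm{RB}(L)\le \mathrm{LP}(L)+C\sqrt{S\log(2+\min\{J,S\})}+2 .$$
Here LP is the value of the configuration linear program, so $S\le \mathrm{LP}(L)\le \mathrm{OPT}(L)$. For capacity B, the expected number of arithmetic operations is $O(n\log B)+\mathrm{poly}(B,\log n)$.

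In particular, the asymptotic random-order ratio of RB is 1.

**Corollary 2.** For every distribution F on (0,1], with support size $J\le\infty$, and for every n,
$$\mathrm{Reg}_n^{\rm RB}(F)\le C\sqrt{n\log(2+\min\{J,n\})}.$$
If F is discrete and perfectly packable, the same bound holds for $EW_n^{\rm RB}(F)$.

Since $J\le B$, the dependence on B in [1,2] improves exponentially. For general F, the gap between [3] and [4] is closed. The bounded-waste guarantee of SS\* can also be kept.

**Theorem 3.** There is one online algorithm that satisfies the bounds of Corollary 2 for every discrete F, and has expected waste $O_F(1)$ whenever $EW_n^{\rm OPT}(F)=O(1)$.

The following matching lower bound is a discrete form of Shor's (see also [10]). I do not claim it as new, but prove it in order to cover all joint ranges of n and J.

**Proposition 4.** For every k there is a perfectly packable distribution $F_k$ with 2k sizes and capacity 6k+2 such that the following holds. If $\min\{k,n\}\ge C$, then every online algorithm A, even one that knows $F_k$, satisfies
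$$\max_{t\le n}\mathrm{Reg}_t^A(F_k)\ge c\sqrt{n\log\min\{k,n\}}.$$

### Method and credit

As in [3,6,9], a packing of past items serves as a template for future items. Matching items only to slots that are already due leads to upright matching, and hence to the factor $\log^{3/4}n$. We instead let an item open a bin ahead of schedule. We keep such bins rare by slightly perturbing each item's *rank*. Sequential ranks are exactly independent and uniform for every list, a classical fact due to Rényi.

The perturbation rule is a variant of Shor's tree scheme [5], with sign-driven biases that cancel across scales. Related dyadic controls appear in [11,12], and Kanoria [12] also uses tree symmetry and a quantile implementation. The new ingredients are:

- the reduction of arbitrary lists and bin configurations to rank balancing;
- the truncation of the tree, which gives log J;
- the grouping by rank, which replaces n by S.

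## 2. Tools

We write $\|X\|_p=(\mathbb E|X|^p)^{1/p}$. "Power of two" means one of 1, 2, 4, ….

**The configuration LP.** Let μ be a finitely supported measure on (0,1], such as a list. LP(μ) is the least total weight of a nonnegative combination of bin configurations that covers μ. It is homogeneous and subadditive, and it lies between the total size of μ and twice that size. Since a slot can hold any smaller item,
$$\mu(x,1]\le\nu(x,1]\ \text{ for all }x\ge 0\quad\Longrightarrow\quad \mathrm{LP}(\mu)\le \mathrm{LP}(\nu).\tag{1}$$

Hoberg and Rothvoss [13] pack any list into $\mathrm{LP}+C\log(2+\mathrm{LP})$ bins in expected polynomial time. It follows that a list with q distinct sizes can be packed into
$$\mathrm{LP}+C\log(2+\min\{q,\mathrm{LP}\})\tag{2}$$
bins. Indeed, compute a fractional solution of cost at most LP+1 that uses at most q configurations [14], and round its weights down. The remaining items have LP value at most the sum of the fractional parts, which is at most q. Apply [13] to them.

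We use three maximal inequalities.

**(P1) Freedman's inequality.** Suppose a martingale starts at 0, has increments bounded by 2, and has total conditional variance at most V. Its maximum absolute value M satisfies $\Pr(M\ge z)\le2e^{-cz^2/(V+z)}$. Hence $\|M\|_{12}\le C\sqrt V$ if $V\ge1$.

**(P2)** For i.i.d. uniform $W_i$, put $H_t(x)=\#\{i\le t:W_i\le x\}$. Then
$$\Pr\Big(\max_{t\le N}\sup_x|H_t(x)-tx|\ge z\Big)\le3e^{-z^2/N}.$$
To see this, note that $K_t=\sup_x|H_t(x)-tx|$ is a submartingale. The Dvoretzky–Kiefer–Wolfowitz–Massart inequality $\Pr(K_N>z)\le2e^{-2z^2/N}$ gives $\mathbb E e^{K_N^2/N}\le3$. Now apply Doob's inequality.

**(P3)** Let $G_j$ count the elements of a uniformly random u-subset of $\{1,\dots,n\}$ that are at most j. Then
$$\mathbb E\max_{j\le v}|G_j-ju/n|\le C\sqrt{uv/n}.$$
For $v\le n/2$, apply Doob's $L^2$ inequality to the martingale $(G_j-ju/n)/(n-j)$, using $\operatorname{Var}G_v\le uv/n$. For larger v, apply this from both ends.

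## 3. The balancer

The balancer has two parameters: a power of two m, and an integer d with $1\le d\le\log_2m$. It receives i.i.d. uniform points $U_1,U_2,\ldots$ of (0,1] and outputs points $Y_1,Y_2,\ldots$ online.

Let $N_t(A)=\#\{i\le t:Y_i\in A\}$. A dyadic interval I has *depth* ℓ if $|I|=2^{-\ell}$. Write $I^-,I^+$ for its left and right halves, and put
$$D_t(I)=N_t(I^-)-N_t(I^+),\qquad \sigma_t(I)=\operatorname{sgn}D_t(I)\in\{-1,0,1\},\qquad \varepsilon=\frac1{4\sqrt d}.$$

Define a function $\varphi_t$ recursively, starting from $\varphi_t(0)=\varphi_t(1)=0$. For each dyadic $I=(x,y]$ of depth less than d, in order of depth, set
$$\bar\varphi=\frac{\varphi_t(x)+\varphi_t(y)}2,\qquad w_t(I)=1-|\bar\varphi|,\qquad \varphi_t\Big(\frac{x+y}2\Big)=\bar\varphi-\varepsilon\, w_t(I)\,\sigma_t(I).$$
Then interpolate linearly. By induction, $|\varphi_t|<1$.

Processing I changes slopes by at most $2\varepsilon/|I|$, so $|\varphi_t'|\le2\varepsilon2^d\le m/2$. Thus $\Psi_t(y)=y+\varphi_t(y)/m$ is an increasing bijection of [0,1] with slope in [1/2, 3/2]. The balancer outputs
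$$Y_{t+1}=\Psi_t^{-1}(U_{t+1}).$$
This takes O(d) operations, by descending the dyadic tree. We always have $|Y_t-U_t|<1/m$.

Define the coarse and fine parts of the imbalance by
$$f_t=\sum_{\operatorname{depth}I<d}\frac{D_t(I)}{|I|}(1_{I^-}-1_{I^+}),\qquad e_t=\sum_{d\le\ell<\log_2m}\ \max_{\operatorname{depth}I=\ell}|D_t(I)|.$$

**Lemma 5.** For every fixed t:

(a) Every interval A whose endpoints are multiples of 1/m satisfies $N_t(A)\le t|A|+\int_Af_t+e_t$.

(b) $\|e_t\|_2\le C2^{-d/4}\sqrt{t+m}$.

(c) $\mathbb E\int_0^1f_t^2\le Cd^2m^2$.

**Proof.** (a) Expand the histogram of $Y_1,\dots,Y_t$, on cells of width 1/m, in the Haar basis. It equals $t+f_t$ plus the terms of depths $d\le\ell<\log_2 m$. The term of I integrates to zero over A unless an endpoint of A is interior to I. In that case it contributes at most $|D_t(I)|/2$. There are at most two such I at each depth.

(b) Let I have depth ℓ with $d\le\ell<\log_2m$. Every $\Psi_i$ is linear on I, so $D_i(I)$ is a martingale. Its total conditional variance up to time t is at most $V=2(t+m)2^{-\ell}$, and $V\ge1$. By (P1), the maximum at depth ℓ has $L^4$ norm at most
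$$(2^\ell CV^2)^{1/4}\le C2^{-\ell/4}\sqrt{t+m}.$$
Sum over ℓ.

(c) Let $I=(x,y]$ have depth $\ell<d$, and put $\alpha=2\varepsilon/m$. Given the past,
$$\Pr(Y_{t+1}\in I^{\mp})=\tfrac12\big(\Psi_t(y)-\Psi_t(x)\big)\mp\tfrac12\alpha\, w_t(I)\sigma_t(I).\tag{3}$$

*Step 1: symmetry.* Let $\mathcal G_\ell$ record which depth-ℓ interval contains each of $Y_1,\dots,Y_t$. For all $i\le t$, it determines $\varphi_i$ at the multiples of $2^{-\ell}$, and hence $w_i(I)$.

The probability of a sequence of depth-(ℓ+1) intervals is a product of factors of the form (3). Exchange $I^-$ and $I^+$ throughout the sequence. This preserves $\mathcal G_\ell$, negates every $D_i(I)$, and preserves $D_i(I')$ for the other intervals I′ of depth ℓ. So it preserves every factor. Therefore $\sigma_t(I)$ is symmetric conditionally on $\mathcal G_\ell$.

*Step 2: $w_t(I)$ is rarely small.* At the midpoint z of I,
$$1\pm\varphi_t(z)=(1\pm\bar\varphi)\,(1\mp\varepsilon_\pm\sigma_t(I)),$$
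where $\varepsilon_\pm=\varepsilon w_t(I)/(1\pm\bar\varphi)\in[0,\varepsilon]$ is $\mathcal G_\ell$-measurable. By Step 1,
$$\mathbb E(1\pm\varphi_t(z))^{-8}\le\frac{(1-\varepsilon)^{-8}+(1+\varepsilon)^{-8}}2\,\mathbb E(1\pm\bar\varphi)^{-8}\le(1+C\varepsilon^2)\,\mathbb E(1\pm\bar\varphi)^{-8}.$$
By convexity, $(1\pm\bar\varphi)^{-8}$ is at most the average of the corresponding values at x and y. Induction on depth bounds all these moments by $(1+C\varepsilon^2)^d\le C$. Hence
$$\mathbb E\,w_t(I)^{-8}\le C\quad\text{for all } t \text{ and } I.\tag{4}$$

*Step 3: drift.* Drop I from the notation and put $v=\frac32|I|$, so that $v\ge\alpha$. By (3),
$$\xi_i=\sigma_{i-1}(D_i-D_{i-1})+\alpha w_{i-1}\sigma_{i-1}^2$$
are martingale differences, bounded by 2, with conditional variance at most v. If $D_t\ne0$, let $j\le t$ be the last index with $D_{j-1}=0$. Then
$$|D_t|=1+\sum_{i=j+1}^t(\xi_i-\alpha w_{i-1}).$$

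Let $r_k=2^k\lceil v/\alpha^2\rceil$ and
$$\Xi_k=\max_{0\le r\le\min(r_k,t)}\Big|\sum_{i=t-r+1}^t\xi_i\Big|.$$
Each of these sums is a difference of two forward partial sums in a fixed window of length at most $r_k$. Since $vr_k\ge1$, (P1) gives $\|\Xi_k\|_{12}\le C\sqrt{vr_k}$.

For $k\ge1$ with $r_{k-1}<t$, let $\bar w_k$ be the average of $w_{i-1}$ over $t-r_{k-1}<i\le t$. By (4) and Jensen's inequality, $\mathbb E\,\bar w_k^{-8}\le C$.

If $t-j\le r_0$, then $|D_t|-1\le\Xi_0$. If $r_{k-1}<t-j\le r_k$, then $|D_t|-1\le\Xi_k-\alpha r_{k-1}\bar w_k$. Using $(a-b)_+\le a^3/b^2$ for $a\ge 0$, $b>0$, and then Cauchy–Schwarz,
$$\mathbb E(|D_t|-1)_+^2\le\mathbb E\,\Xi_0^2+\sum_k\mathbb E\frac{\Xi_k^6}{(\alpha r_{k-1}\bar w_k)^4}\le Cvr_0+C\sum_{k\ge1}\frac{v^3}{\alpha^4r_k}\le C\frac{v^2}{\alpha^2}.$$

Thus $\mathbb E D_t(I)^2\le Cdm^2|I|^2$. By orthogonality, $\int f_t^2=\sum_I D_t(I)^2/|I|$. Each of the d depths therefore contributes at most $Cdm^2$ in expectation. ∎

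## 4. The algorithm

Let $X_1,X_2,\ldots$ be the arriving sizes. Order the items by decreasing size, breaking ties with independent uniform tags. Let $\rho_t\in\{1,\dots,t\}$ be the rank of item t among the first t items, and put
$$U_t=(\rho_t-V_t)/t,$$
where the $V_t$ are independent and uniform on [0,1). The relative order of the items is a uniform permutation, so the $\rho_t$ are independent and uniform. Hence **the $U_t$ are i.i.d. uniform on (0,1]**.

The first item gets its own bin. For each power of two T, *phase T* packs items $T+1,\dots,2T$ as follows.

**Parameters.** Call the first T items the *sample*. Write their sizes as $a_1\ge\dots\ge a_T$, and put $a_j=1$ for $j\le0$. Let Z be their total size and $J_T$ their number of distinct sizes. Define s, h, R and $g_k$ (for $k\ge0$) as the least powers of two satisfying
$$s\ge Z,\qquad 2^h\ge1+\min\{J_T,s\},\qquad R\ge\sqrt{s/h},\qquad g_k\ge\kappa\,2^{3k/4}\sqrt{sh}.$$
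The absolute constant $\kappa\ge1$ is fixed in Lemma 8. Note that:

- $s\le T$, and $a_j\le s/j$ for $j\ge1$;
- $h\le2\log_2(1+\min\{J_T,s\})$;
- R divides every $g_k$.

Fix a constant $s_*\ge2$ such that $s\ge s_*$ and $h\le2\log_2(1+s)$ imply $\sqrt{s/h}\ge16\kappa$. If $s<s_*$, the phase is *light*, and its items go to one Next Fit packing shared by all light phases. Otherwise the phase is *heavy* and proceeds as follows.

**Blocks and types.** Put $s_k=2^ks$. Partition (0,T] into *blocks* $Q_0=(0,s]$ and $Q_k=(s_{k-1},s_k]$ for $1\le k\le\log_2(T/s)$. The choice of $s_*$ ensures $g_k\le|Q_k|/4$.

Partition $Q_k$ into $m_k=|Q_k|/g_k$ *columns* $(ig_k,(i+1)g_k]$. On such a column, define the rounded size
$$b(y)=a_{(i-2)g_k}.$$
A *type* is a maximal interval A within a block on which b is constant. Write b(A) for its value. Block $Q_k$ has at most $\min\{J_T+1,s_k\}\le2^{h+k}$ types.

**Template.** For each type A, take $|A|/R$ slots of size b(A), labelled A. Pack all these slots using (2), into M bins. This packing is the *template*. The phase has copies 1, 2, 3, … of the template available. A bin is counted only once it receives an item.

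**Placement.** Each block $Q_k$ has a fresh balancer, rescaled to $Q_k$, with parameters
$$m=m_k,\qquad d=d_k=\min\{\log_2m_k,\ 4h+8k\}.$$
For item t:

1. Compute $P_t=TU_t$ and find the block $Q_k$ containing it.
2. Feed $P_t$ to that block's balancer. Its output $Y_t\in Q_k$ satisfies $|Y_t-P_t|<g_k$. Let A be the type containing $Y_t$.
3. If $X_t\le b(A)$, put the item in a free A-slot in the earliest copy that has one. Otherwise *reject* the item, which means giving it its own bin.

The packing is feasible, and n is never used.

**Running time.** All steps take expected polynomial time. For capacity B we have $s\ge T/B$, so k, h and $d_k$ are all $O(\log B)$. Ranks take $O(\log B)$ operations with a tree of size counts, choosing the rank among equal sizes uniformly.

In this case the LP in (2) can be solved in time $\mathrm{poly}(B,\log n)$ through the flow formulation of [1, Section 5]. The residual list passed to [13] has at most $B^2$ items. The remaining bookkeeping takes O(T) per phase.

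## 5. Analysis of a heavy phase

Fix a phase $T<n$. It contains $r=\min\{2T,n\}-T$ items. Put $\theta=r/T$.

**Lemma 6.** $MR\le\mathrm{LP}(\text{sample})+C\sqrt{sh}$. In particular, $MR\le Cs$ and $M\le C\sqrt{sh}$.

**Proof.** R copies of the template's slots form the list $L'=(b(1),\dots,b(T))$. If the integers y and $y-3g_k$ both lie in $Q_k$, charge b(y) to the sample item $a_{y-3g_k}\ge b(y)$. This charging is injective.

In block $Q_k$, there remain $3g_k$ uncharged entries. Each has size at most $2^{2-k}$. This is trivial for k=0, and for $k\ge1$ it follows from $(i-2)g_k\ge2^{k-2}s$. By (1) and subadditivity,
$$\mathrm{LP}(L')\le\mathrm{LP}(\text{sample})+C\sum_k2^{-k}g_k\le\mathrm{LP}(\text{sample})+C\sqrt{sh}\le Cs.$$
The list L′ has at most $J_T+1$ sizes, so (2) gives $M\le\mathrm{LP}(L')/R+Ch$. Finally, $Rh\le2\sqrt{sh}$. ∎

The parameters s, h and the types depend on the sample values, which are correlated with later ranks. **We therefore never condition on the sample.** Instead, we fix powers of two s and h with
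$$s_*\le s\le T,\qquad h\le2\log_2(1+s).$$
For each such pair, the blocks and balancers are defined from the $U_t$ alone, whether or not the algorithm selects that pair. All norms below are unconditional.

**Lemma 7.** There is a random variable $E_{s,h}\ge0$ with $\|E_{s,h}\|_2\le C\sqrt{sh}$ such that, whenever the phase selects (s,h), it uses at most $\theta\,\mathrm{LP}(\text{sample})+E_{s,h}$ bins from copies of the template.

**Proof.** Let $\nu_k$ be the number of items of the phase with $P_t\in Q_k$. It is binomial with mean $\theta|Q_k|$. Given which block each $P_t$ lies in, the inputs of each balancer are i.i.d. uniform. Let $f^{(k)}$ and $e^{(k)}$ be the quantities of Lemma 5 for balancer k after its $\nu_k$ inputs. Put
$$\eta=\sum_k\Big|\frac{\nu_k}{|Q_k|}-\theta\Big|,\qquad \Theta=\sum_k\frac1{|Q_k|}\int_0^1(f^{(k)})^2,\qquad e=\sum_k2^{h+k}e^{(k)}.$$
These do not depend on the types. Note that $e^{(k)}=0$ unless $d_k=4h+8k$. The binomial variance and Lemma 5 give
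$$\begin{aligned}
\|\eta\|_2&\le\sum_k|Q_k|^{-1/2}\le C/\sqrt s,\\
\mathbb E\,\Theta&\le C\sum_k\frac{d_k^2|Q_k|}{g_k^2}\le C\sum_k\frac{(h+k)^2}{h}2^{-k/2}\le Ch,\\
\|e\|_2&\le C\sum_k2^{h+k}\,2^{-h-2k}\sqrt{s_k}\le C\sqrt s.
\end{aligned}\tag{5}$$

Now suppose the phase selects (s,h). For a type $A\subseteq Q_k$, let $A'\subseteq(0,1]$ be its rescaled image, and put $u_A=|\int_{A'}f^{(k)}|/|A|$. Since $|A'|=|A|/|Q_k|$, Cauchy–Schwarz gives $\sum_A|A|u_A^2\le\Theta$. By Lemma 5(a), at most
$$(\theta+\eta+u_A)|A|+e^{(k)}$$
items are assigned type A.

For each bin β of the template, let $u_\beta$ be the largest $u_A$ among its slots. Mark the first $\lceil R(\theta+\eta+u_\beta)\rceil$ copies of β.

The first $\lceil R(\theta+\eta+u_A)\rceil$ copies of the template contain at least $(\theta+\eta+u_A)|A|$ slots of type A. All of them lie in marked bins, and they are filled before any other A-slot. So at most $e^{(k)}$ items of type A enter unmarked bins. In total, at most e unmarked bins are used.

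Type A has $|A|/R$ slots in the template, so $\sum_\beta u_\beta^2\le\Theta/R$. Hence $R\sum_\beta u_\beta\le\sqrt{MR\,\Theta}$. The number of bins used is therefore at most
$$\theta MR+M+MR\eta+\sqrt{MR\,\Theta}+e.$$
By Lemma 6 we may take $E_{s,h}=C(\sqrt{sh}+s\eta+\sqrt{s\Theta})+e$. The norm bound follows from (5). ∎

**Lemma 8.** If κ is a sufficiently large constant, there is a random variable $E'_{s,h}\ge 0$ with $\|E'_{s,h}\|_2\le C\sqrt s$ that bounds the number of rejections whenever the phase selects (s,h).

**Proof.** Assign independently drawn uniform order statistics to the n items according to their relative order. This gives i.i.d. uniform variables $W_1,\dots,W_n$, with smaller W for items that come earlier in the decreasing order. In the notation of (P2), $\rho_t=H_t(W_t)$. Put
$$\pi_k=\min\{1,8s_k/T\},\qquad K_k=\max_{t\le T+r}\ \sup_{x\le\pi_k}|H_t(x)-tx|.$$

We first show that, with constants independent of κ,
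$$\Pr(K_k\ge z)\le Ce^{-cz^2/(s_k+z)}.\tag{6}$$
By (P1), outside an event of this probability we have $|H_t(\pi_k)-t\pi_k|<z/2$ for all $t\le T+r$. At most $16s_k+z$ of the points then lie in $[0,\pi_k]$. Given their indices, they are i.i.d. uniform there. So (P2) bounds the probability that $|H_t(x)-H_t(\pi_k)x/\pi_k|\ge z/2$ for some t and some $x\le\pi_k$. This proves (6).

Suppose $K_k<s_k$, and consider an item t of the phase with $P_t\in Q_k$. Then $\rho_t\le2P_t+1\le3s_k$. This forces $W_t\le\pi_k$, since otherwise $\rho_t\ge H_t(\pi_k)>7s_k$. Consequently
$$P_t\le TW_t+K_k,\qquad H_T(W_t)\ge TW_t-K_k.$$

Suppose this item is assigned type A and rejected. Then $X_t>b(A)=a_j$ for an index j with $1\le j<Y_t-2g_k<P_t-g_k$. Let $j_A$ be the number of sample items strictly larger than b(A), so that $j_A<j$. Every sample item preceding item t in the decreasing order is larger than b(A). Hence $H_T(W_t)\le j_A$, and
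$$TW_t-K_k\le j_A<TW_t+K_k-g_k.$$

It follows that $K_k>g_k/2$ and $|W_t-j_A/T|\le K_k/T$. A subinterval of $[0,\pi_k]$ of length at most $2K_k/T$ contains at most $6K_k$ of $W_1,\dots,W_{T+r}$. Since $Q_k$ has at most $2^{h+k}$ types, the number of rejections is at most
$$E'_{s,h}=\sum_k\Big(6\cdot2^{h+k}K_k\,1\{K_k>g_k/2\}+\nu_k\,1\{K_k\ge s_k\}\Big).$$

By (6), Hölder's inequality and $g_k\le s_k$,
$$\|K_k1\{K_k>g_k/2\}\|_2\le\|K_k\|_4\Pr(K_k>g_k/2)^{1/4}\le C\sqrt{s_k}\,e^{-c\kappa^2h2^{k/2}}.$$
Since $h+2k\le3h2^{k/2}$, we can fix κ so that the exponential is at most $2^{-h-2k}$. The norms of the first terms of $E'_{s,h}$ then sum to at most $C\sqrt s$. Similarly, $\|\nu_k1\{K_k\ge s_k\}\|_2\le Cs_ke^{-cs_k}$, and these sum to at most C. ∎

## 6. Proofs of Theorem 1 and Corollary 2

Fix a phase T. The sample's total size Z has mean $S_T=ST/n$. Its variance is at most $S_T$, because we sample without replacement and sizes are at most 1. We bound three contributions.

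**The sample's LP value.** Let class j consist of the items with sizes in $(2^{-j-1},2^{-j}]$. It has at most $2^{j+1}S$ items. Let $\Delta_j\ge0$ be the maximum, over x, of
$$\#\{\text{class-}j\text{ sample items larger than }x\}-\frac Tn\,\#\{\text{class-}j\text{ items of }L\text{ larger than }x\}.$$
Enumerate L with class j first, in decreasing order. Then (P3) gives $\mathbb E\Delta_j\le C\sqrt{2^jS_T}$.

In the sense of (1), the sample is dominated by $(T/n)L$ together with mass $\Delta_j$ at size $2^{-j}$ for each j. Hence
$$\mathbb E\,\mathrm{LP}(\text{sample})\le\frac Tn\mathrm{LP}(L)+C\sqrt{S_T}.\tag{7}$$

**The error in a heavy phase.** Write $(\hat s,\hat h)$ for the selected pair. In a heavy phase, $\hat s<2Z\le2S$. So $\hat h\le h_{\max}:=2\log_2(1+\min\{J,2S\})$.

Apply Lemmas 7 and 8 with Cauchy–Schwarz, summing over powers of two. The expected error is at most
$$\sum_{s,\ h\le h_{\max}}\mathbb E\big[1\{\hat s=s\}(E_{s,h}+E'_{s,h})\big]\le C\sqrt{h_{\max}}\sum_{s\ge2}\sqrt{s\Pr(\hat s=s)}.$$
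In the last sum, the terms with $s<4S_T$ total at most $C\sqrt{S_T}$. For $s\ge4S_T$, Chebyshev's inequality gives
$$\Pr(\hat s=s)\le\Pr(Z>s/2)\le16S_T/s^2,$$
so these terms also total at most $C\sqrt{S_T}$. The expected error is thus at most $C\sqrt{S_Th_{\max}}$.

**A light phase.** Let Z′ be the total size of the phase's items. It has mean $\theta S_T$ and variance at most $S_T$. If the phase is light, then $Z\le s_*$, so
$$Z'\le|Z'-\theta S_T|+|Z-S_T|+\sqrt{s_*Z}.$$
Hence the phase sends expected size at most $C\sqrt{S_T}$ to Next Fit. Next Fit uses at most one bin more than twice the total size it receives.

**Summing over phases.** We have $\sum_T\theta T=n-1$ and $\sum_T\sqrt{S_T}\le C\sqrt S$. Counting also the first item's bin,
$$\mathbb E\,\mathrm{RB}(L)\le\mathrm{LP}(L)+C\sqrt{S(1+h_{\max})}+2.$$
This proves Theorem 1. ∎

**Proof of Corollary 2.** Given its multiset of sizes, an i.i.d. list $L_n$ is in uniformly random order. Theorem 1 with $S\le n$ gives the regret bound.

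For discrete F,
$$n\,\mathrm{LP}(F)\le\mathbb E\,\mathrm{LP}(L_n)\le n\,\mathrm{LP}(F)+C\sqrt n.\tag{8}$$
The first inequality is Jensen's. For the second, (P2) shows that $L_n$ is dominated by nF plus a mass at size 1 of expectation $O(\sqrt n)$.

If F is perfectly packable, the first inequality forces LP(F) to equal the mean item size. The second inequality and Theorem 1 then give the waste bound. ∎

## 7. Keeping bounded waste: proof of Theorem 3

We use the algorithm SS′ of [1]. Suppose $EW_n^{\rm OPT}(F)=O(1)$. Let $\tau_0$ be the first time all sizes of F have appeared; it has an exponential tail. Let $\phi_j$ be the Euclidean norm of the vector that counts the partially filled bins at each level after SS′ has packed j items. The proof of [1, Theorem 3.10(ii)] establishes, through Hajek's lemma, that
$$\sup_{j\ge0}\mathbb E\,e^{c_F\phi_{\tau_0+j}}<\infty\quad\text{for some }c_F>0.$$
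The waste after j items is at most $\min\{j,\sqrt B\phi_j\}$. So the expected waste is $O_F(1)$ uniformly in j. After adjusting $c_F$, a union bound also gives
$$\Pr(\text{waste of SS}'\text{ after }j\text{ items}>z)\le C_F\,j\,e^{-c_Fz}.\tag{9}$$

**The algorithm.** Run SS′. If at global time t the waste of the current run exceeds $\sqrt t$, declare a *failure*. Pack items $t+1,\dots,2t$ with a fresh run of RB, and then start a fresh run of SS′. Every run uses its own bins.

**Any discrete F.** Successive failure times at least double. An SS′ run that fails at time t has waste at most $\sqrt t+1$, and a final unfailed run has waste at most $\sqrt n$. So all SS′ runs together have waste $O(\sqrt n)$.

The choice of run for an item is made before its size is seen. Each item given to SS′ therefore has conditional expected size at most LP(F).

By Theorem 1 and (8), an RB run of $r\le t$ items after a failure at time t uses at most
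$$r\,\mathrm{LP}(F)+C\sqrt{t\log(2+\min\{J,n\})}$$
bins in conditional expectation. Summing, the expected number of bins is at most $n\,\mathrm{LP}(F)+C\sqrt{n\log(2+\min\{J,n\})}$. By (8), both bounds of Corollary 2 follow.

**Bounded-waste F.** Apply (9) with a union bound over the starting time of the run. A failure occurs at time t with probability at most $C_Ft^2e^{-c_F\sqrt t}$. The failed run and the following RB run waste at most 2t together. Summing over t, both their expected total waste and the expected number of failures are $O_F(1)$.

It remains to bound the waste of a final unfailed run. This is at most the sum, over all times at which an SS′ run starts, of the waste that an uninterrupted SS′ run from that time would have at time n. Each term has conditional expectation $O_F(1)$, and the expected number of terms is $O_F(1)$. ∎

## 8. The lower bound: proof of Proposition 4

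Following Shor [4], we view the packing as a planar matching. We then prove an estimate of Ajtai–Komlós–Tusnády type [15].

Item t has size $\frac12+\zeta_t\frac{i_t}{6k+2}$, where $\zeta_t\in\{\pm1\}$ and $i_t\in\{1,\dots,k\}$ are independent and uniform. This defines $F_k$. Complementary sizes fill a bin exactly, so (2) and (8) give $EW_t^{\rm OPT}(F_k)\le C\sqrt t$. It therefore suffices to prove the lower bound for $w=\max_{t\le n}EW_t^A(F_k)$.

**From packings to matchings.** Put $p_t=(i_t/k,\,t/n)$. All sizes lie in (1/3, 2/3). So a bin holds one item, two items of negative sign, or a *mixed pair* with opposite signs. In the packing at time n, define
$$\Lambda=\sum_{\text{mixed pairs }\{t,u\}}|p_t-p_u|_1+2\,\#\{\text{items not in mixed pairs}\}.$$
We make three observations.

- A mixed pair wastes at least $|i_t-i_u|/(8k)$.
- A mixed pair's bin holds a single item, and so wastes at least 1/3, for $|t-u|$ time steps.
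- The number of items outside mixed pairs is at most $|\sum_t\zeta_t|$ plus twice the number of single-item bins.

Together they give $\mathbb E\Lambda\le C(w+\sqrt n)$.

**A random field.** Work on the torus $\mathbb R^2/\mathbb Z^2$. Put $q=\lfloor\min\{k,\sqrt n\}/2\rfloor$ and $\omega(\xi)=\prod_{j=1}^2(1-|\xi_j|/q)_+$. These are the Fourier coefficients of the Fejér kernel Φ, which satisfies $\int|\Phi|=1$. Define
$$\Gamma(z)=\sum_{\xi\in\mathbb Z^2\setminus\{0\}}\frac{\omega(\xi)}{|\xi|}e^{2\pi i\xi\cdot z},\qquad G(z)=\sum_{t\le n}\zeta_t\,\Gamma(z-p_t).$$

The polynomial $\Gamma^2$ has degree less than $\min\{k,n\}$ in each variable. Its average over any translate of the $k\times n$ grid thus equals its integral. So, for every z,
$$\mathbb E\,G(z)^2=n\int\Gamma^2\ge cn\log q.$$
The summands of G(z) are independent, symmetric and bounded by $Cq\le C\sqrt n$. Hence $\mathbb E\,G(z)^4\le C(\mathbb E\,G(z)^2)^2$. By the Paley–Zygmund inequality, with $\lambda=c\sqrt{n\log q}$,
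$$\mathbb E\,\operatorname{area}\{z:|G(z)|>\lambda\}\ge c.\tag{10}$$

**Bounding the field by the matching.** Let $\mathcal R_j$ be the periodic Riesz transform, with multiplier $-i\xi_j/|\xi|$. Then $\partial_j\Gamma=-2\pi\mathcal R_j\Phi$. Integrating along the segment from p′ to p gives
$$\Gamma(\cdot-p)-\Gamma(\cdot-p')=\mathcal R_1\psi_1+\mathcal R_2\psi_2,\qquad\int(|\psi_1|+|\psi_2|)\le2\pi|p-p'|_1.$$
Since $\int\Gamma=0$, averaging over p′ in the unit square represents $\Gamma(\cdot-p)$ alone in the same way, with bound 4π.

Summing over mixed pairs and the remaining items represents G in this form, with bound $2\pi\Lambda$. The Calderón–Zygmund weak-type inequality [16] states that $\lambda\operatorname{area}\{|\mathcal R_j\psi|>\lambda\}\le C\int|\psi|$. It gives
$$\lambda\operatorname{area}\{|G|>\lambda\}\le C\Lambda.$$

Taking expectations and using (10), we obtain $c\sqrt{n\log q}\le C(w+\sqrt n)$. When $\min\{k,n\}$ is large, $\log q\ge c\log\min\{k,n\}$ and the $\sqrt n$ terms are absorbed. ∎
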